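\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
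\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Realizing scattering matrices]{Realizing electromagnetic scattering matrices with a single dielectric: volume vs thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which scattering matrices can be produced by a body made of one given lossless, isotropic, non-magnetic dielectric. We show that, at any finite set of frequencies and for any nonzero contrast, these matrices are dense among all those allowed by unitarity and reciprocity. A volume proportional to the number of controlled channels suffices, and this is optimal up to a logarithm. In particular, a slab whose thickness is {\it independent} of its width can imitate any lossless reciprocal device of that width, with an exponentially small error. We also show that the scattering cross section of bodies confined to a fixed ball is unbounded. The proofs use resonators which are perfectly hidden from the exterior and are then weakly coupled to it.
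\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The response of a bounded body to electromagnetic waves of a given frequency is described by its scattering matrix. If the body is lossless and reciprocal, this operator is unitary and symmetric. The realizability problem asks for the converse: which unitary symmetric operators can be obtained from a given material, and how much room is needed? Cloaking, illusion, and the design of lenses and mode converters are special cases.

Complete answers are known for networks, or when extreme materials are allowed. Reck et al.\ \cite{Reck} and D.~A.~B.~Miller \cite{Miller13} showed that arrays of ideal beam splitters and phase shifters realize all finite unitary matrices. Camar-Eddine and Seppecher \cite{CS} determined the closure of the set of conductivity energies when the contrast is unbounded. Milton and Seppecher characterized the fixed-frequency responses of discrete networks \cite{MS08} and of electromagnetic circuits \cite{MS10}; the latter are built from components with extreme permittivity and permeability. For the Schr\"odinger equation and a single incident direction, Ramm \cite{Ramm} approximated any far field by means of unrestricted potentials.

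For Maxwell's equations with a prescribed material, much of the literature concerns limitations; see the survey \cite{Chao}. Miller \cite{Miller23} counted the channels which must cross a device sideways and deduced from a diffraction heuristic a lower bound for its thickness. For an imaging device this bound grows linearly with the width. Bounds for the cross section of a body of given size and material are known in the presence of absorption \cite{Limits}, but they diverge in the lossless limit. Large cross sections have been obtained by aligning resonances in dispersive layered particles \cite{RF}. To our knowledge, the closure of the set of scattering matrices of a fixed dielectric has not been determined, and it was not known whether its cross section is bounded in a fixed ball.

In this paper, we settle these questions at finitely many frequencies. The material has permeability $1$ and an arbitrary permittivity $\eps_*\neq1$, and it is placed in vacuum. The results are as follows.

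\begin{enumerate}
\item[i)] Unitarity and reciprocity are the {\it only} constraints on the closure of the set of scattering matrices. Different frequencies can be treated independently (Theorem~\ref{thm1}).
\item[ii)] A volume of order $N$ suffices to control $N$ channels (Theorem~\ref{thm2}), and a volume of order $N/\log N$ is necessary (Section~\ref{sect-opt}). A slab or a coating of {\it bounded} thickness is therefore enough, however large its area (Corollary~\ref{cor1}).
\item[iii)] The cross section of bodies contained in a ball of fixed, sufficiently large radius is unbounded (Theorem~\ref{thm3}).
\end{enumerate}

The structures obtained are very fine and sharply resonant. We give no estimate of their feature size or bandwidth, and we make no claim about a continuum of frequencies or about absorbing materials.

Our approach comes from the work of Nguyen and Tran \cite{NT} on approximate cloaking without a lossy layer. There, a resonant field inside the cloaked region is coupled to the exterior through a small parameter $\rho$. Its amplitude can be of order $1/\rho$, and this makes the cloak more visible. They analyse the limit by splitting off the resonant space and dividing what remains by $\rho$, which leads to a non-local system. We use this mechanism for design. We construct a resonator which is exactly hidden, and couple it to the exterior by a perturbation of size $t$ of the permittivity. Its amplitude is of order $1/t$, and as $t\to0$ it produces a non-local term of rank one which we can choose freely.

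Several other ideas are borrowed. The hidden resonator is a counterexample to unique continuation in the manner of Pli\'s \cite{Plis} and K.~Miller \cite{KMiller}. Compactly supported solutions were constructed by Filonov \cite{Filonov} for scalar equations and by Demchenko \cite{Demchenko} for Maxwell's equations, and their relevance to cavity optimization was noted by Eller and Karabash \cite{EK}. Weakly perturbed bound states in the continuum are a familiar source of sharp resonances \cite{Hsu}. The freedom in the rank one term is a Runge property (see \cite{HLL} for Maxwell's equations), known to engineers as superdirectivity \cite{BB}. Unwanted resonances are handled with the fractional moment bound of Aizenman and Molchanov \cite{AM}.

\section{Statement of the main results}

Throughout, a permittivity is a measurable, real, symmetric, bounded and uniformly elliptic matrix field $\eps$ on $\R^3$ which equals $I$ outside a bounded set. At frequency $\omega>0$, the electric field $E\in H_{\loc}(\curl,\R^3)$ satisfies
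\begin{equation}\label{maxwell}
\curl\curl E=\omega^2\eps E .
\end{equation}
We write $B_R$ for the open ball of radius $R$ centered at the origin, and $\|\cdot\|_1$ for the trace norm.

Let $X$ be the space of complex tangential $L^2$ fields on $\bS^2$. For $g\in X$, set
\[
\cH g(x)=\frac{\omega^{3/2}}{4\pi}\int_{\bS^2}e^{i\omega x\cdot\theta}g(\theta)\,d\theta,
\qquad (\cC g)(\theta)=\overline{g(-\theta)}.
\]
We call $g$ {\it real} if $\cC g=g$, which means that $\cH g$ is a real field. Assume that the scattering problem for \eqref{maxwell} with the Silver--M\"uller condition is uniquely solvable. Let $E_\infty(\cdot\,;\theta,e)$ be the far field pattern produced by the plane wave $e\,e^{i\omega x\cdot\theta}$, where $e\perp\theta$. The far field operator and the scattering matrix are
\[
Fg=\int_{\bS^2}E_\infty(\cdot\,;\theta,g(\theta))\,d\theta,\qquad S(\omega,\eps)=I+\frac{i\omega}{2\pi}F .
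\]
It is classical (see \cite{CK}) that $S(\omega,\eps)$ belongs to
\[
\cS=\big\{S:X\to X \text{ unitary};\ \ \cC S\cC=S^*,\ \ S-I\text{ is of trace class}\big\}.
\]
The identity $\cC S\cC=S^*$ is reciprocity.

We fix once and for all a constant $\eps_*\in(0,\infty)\setminus\{1\}$ and distinct frequencies $\omega_1,\dots,\omega_m>0$. A {\it body} is a finite union $A$ of cubes. Its permittivity $\eps_A$ equals $\eps_*$ in $A$ and $1$ elsewhere, and the scattering problem for $\eps_A$ is uniquely solvable \cite{BCT}. Our first result is the following.

\begin{theorem}\label{thm1}
Let $S_1,\dots,S_m\in\cS$ and $\eta>0$. There exists a body $A$ such that
\[
\|S(\omega_j,\eps_A)-S_j\|_1<\eta\quad\text{for }1\le j\le m .
\]
\end{theorem}

We next prescribe where the material may be placed. We also allow a given object inside the device.

\begin{definition}\label{def-design}
Let $D$ be a bounded Lipschitz domain, and let $\cO\subset D$ be empty or the closure of a Lipschitz open set, with $\dist(\cO,\R^3\setminus D)\ge2$. If $\Omega=D\setminus\cO$ and $\R^3\setminus\cO$ are connected, we call $\Omega$ a {\it design region}. An {\it object} is a permittivity $\eps_\cO$, equal to $I$ outside $\cO$, for which \eqref{maxwell} has no nonzero solution supported in $\cO$ at the frequencies $\omega_j$. For a body $A\subset\Omega$, we denote by $\eps_{A,\cO}$ the permittivity equal to $\eps_\cO$ in $\cO$ and to $\eps_A$ elsewhere.
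\end{definition}

The condition on $\eps_\cO$ holds whenever unique continuation does, for instance in the piecewise Lipschitz setting of \cite{BCT}.

Let $X_n\subset X$ be the span of the vector spherical harmonics of degree at most $n$. It is invariant under $\cC$ and has dimension $N_n=2n(n+2)$. Let $\Pi_n$ be the orthogonal projection onto $X_n$, and set
\[
\cS_n=\{S\in\cS;\ S=I\text{ on }X_n^\perp\}.
\]

\begin{theorem}\label{thm2}
There exist $\ell,C_1\ge1$, depending only on $\eps_*,\omega_1,\dots,\omega_m$, with the following property. Let $\Omega\subset B_R$ be a design region and let $n\ge C_1R$ be an integer. Assume that $\Omega$ contains $mN_n$ disjoint balls of radius $\ell$. Then, for every object $\eps_\cO$ and all $S_1,\dots,S_m\in\cS_n$, there exists a body $A\subset\Omega$ such that the scattering problems for $\eps_{A,\cO}$ are uniquely solvable and
\begin{equation}\label{thm2-est}
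\|S(\omega_j,\eps_{A,\cO})-S_j\|_1\le e^{-n}\quad\text{for }1\le j\le m .
\end{equation}
\end{theorem}

We may assume that $C_1\ge\max_j\omega_j$. Then $X_n$ contains all the harmonics of degree at most $\omega_jR$, which are the usual propagating channels of $B_R$.

\begin{corollary}\label{cor1}
There exists $h>0$, depending only on $\eps_*,\omega_1,\dots,\omega_m$, such that for all $W\ge h$ the conclusion of Theorem~\ref{thm2} holds with $n=\lceil2C_1W\rceil$ for the slab and for the shell
\[
\Omega=(-W,W)^2\times(-h/2,h/2)\qquad\text{and}\qquad\Omega=B_{2W}\setminus\overline{B_{2W-h}} .
\]
\end{corollary}

\begin{remark}
Let $Q=\operatorname{diag}(-1,-1,1)$, and define $S\in\cS_n$ by $(Sg)(\theta)=Qg(Q\theta)$ for $g\in X_n$. A wave converging to $(x_1,x_2,0)$ then leaves as if it came from $(-x_1,-x_2,0)$, so $S$ is an inverting imager. By Corollary~\ref{cor1}, it is realized up to an error $e^{-n}$ by a slab whose thickness does not depend on $W$. A thickness bound of the kind proposed in \cite{Miller23} thus needs an additional hypothesis, for instance on bandwidth or losses. For the shell, the choice $S_j=I$ gives a cloak adapted to the object, and other choices give illusions.
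\end{remark}

\begin{remark}
The helicity spaces $X^\pm=\{g;\ i\theta\times g=\pm g\}$ are invariant under $\cC$. If $v\in X^+$ is a real unit vector, then $I-2v\otimes v\in\cS$, and this operator acts trivially on $X^-$. By Theorem~\ref{thm1}, every dielectric comes arbitrarily close to the maximal electromagnetic chirality of \cite{FFR}.
\end{remark}

Our last result concerns the cross section at the frequency $\omega_1$,
\[
\Sigma(A)=\sup_{\theta\in\bS^2,\ e\perp\theta,\ |e|=1}\ \int_{\bS^2}|E_\infty(\hat x;\theta,e)|^2\,d\hat x .
\]

\begin{theorem}\label{thm3}
With $\ell$ as in Theorem~\ref{thm2}, we have $\sup\Sigma(A)=+\infty$, where the supremum is taken over all bodies $A\subset B_\ell$.
\end{theorem}

We now outline the proofs. We work with the reactance operator $K$, of which $S$ is the Cayley transform. By homogenization, we may use any anisotropic permittivity close to a suitable constant. We place one hidden resonator in each ball of radius $\ell$ (Lemma~\ref{lem-res}). Each resonator can add an arbitrary real symmetric operator of rank one to $K$ (Lemma~\ref{lem-act}). The medium which holds the resonators scatters strongly itself. However, after a suitable choice of one parameter, its reactance is almost confined to $X_n$ (Lemma~\ref{lem-avg}). Thus $N_n$ resonators per frequency suffice both to cancel it and to create the target.

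Section~\ref{sec-pre} collects facts on the integral equation and on homogenization. The theorems are proved in Section~\ref{sec-main}, and the optimality of the volume is discussed in Section~\ref{sect-opt}.

\section{Preliminaries}\label{sec-pre}

We use two forms of the unique continuation principle for \eqref{maxwell} in a connected open set. If $\eps$ is a scalar constant there, solutions are real analytic. If $\eps$ is locally Lipschitz there, a solution which vanishes in a ball vanishes identically \cite{NW}.

Fix $\omega>0$ and a ball $B$ which contains the support of $\chi=\eps-I$. We write $L^2$ for $[L^2(B)]^3$, extend sources by zero, and regard $\cH$ as a Hilbert--Schmidt operator from $X$ to $L^2$. Set
\[
Gf=(\omega^2+\nabla\dive)(\Phi_\omega*f),\qquad \Phi_\omega(x)=\frac{\cos\omega|x|}{4\pi|x|}.
\]
The operator $G$ is real, bounded and self-adjoint on $L^2$, and $(\curl\curl-\omega^2)Gf=\omega^2f$ in $\R^3$. Its outgoing counterpart, obtained with the kernel $e^{i\omega|x|}/(4\pi|x|)$, is $G+i\cH\cH^*$. The scattering problem therefore reads
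\begin{equation}\label{LS}
E=\cH g+(G+i\cH\cH^*)\chi E,\qquad Sg=g+2i\cH^*\chi E .
\end{equation}
Solutions of such integral equations are extended to $\R^3$ by their right-hand side. If $\varphi\in H(\curl,\R^3)$ is supported in $\overline B$, then convolution and integration by parts give
\begin{equation}\label{nonrad}
Gq=\varphi\quad\text{and}\quad\cH^*q=0,\qquad\text{whenever }q:=\omega^{-2}(\curl\curl-\omega^2)\varphi\in L^2 .
\end{equation}

Let $P$ be the compression to $L^2$ of the orthogonal projection of $[L^2(\R^3)]^3$ onto gradients. Then $0\le P\le I$, and $G+P$ is compact because its kernel is weakly singular. The operator $I+P^{1/2}\chi P^{1/2}$ is coercive. Hence $I+P\chi$ is invertible, with a bound depending only on the ellipticity constants, and $I-G\chi$ is Fredholm of index zero. Set
\[
\cN=\ker(I-G\chi).
\]
By \eqref{nonrad}, $\cN$ contains every compactly supported solution of \eqref{maxwell}. We call $\eps$ {\it regular} at $\omega$ if it contains nothing else. Except in \eqref{LS} and when $S$ is involved, we work with real fields and real $g$.

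\begin{lemma}\label{lem-K}
Assume that $\eps$ is regular at $\omega$. Then $\cH^*\chi\cN=\{0\}$, and the following hold.
\begin{enumerate}
\item[i)] The equation $E=G(\chi E+f)$ is solvable if and only if $f\perp\cN$. Let $\cR f$ be the solution orthogonal to $\cN$, and set $\cR=0$ on $\cN$. Then $\cR$ is bounded and self-adjoint.
\item[ii)] The equation $E=\cH g+G\chi E$ has a unique solution $E_g\perp\cN$. The reactance operator $Kg:=\cH^*\chi E_g$ is real, symmetric and of trace class, and
\begin{equation}\label{recip}
\langle E_g,f\rangle=\langle g,\cH^*(\chi\cR f+f)\rangle\quad\text{for }f\perp\cN .
\end{equation}
\item[iii)] If $\cN=\{0\}$, then \eqref{LS} is uniquely solvable and $S=\kappa(K)$, where
\[
\kappa(K):=(I+iK)(I-iK)^{-1}.
\]
\end{enumerate}
Moreover, $\|\kappa(K)-\kappa(K')\|_1\le2\|K-K'\|_1$ for all self-adjoint $K,K'$ of trace class.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{nonrad}. The kernel of the adjoint $I-\chi G$ is $\chi\cN$. For $z\in\cN$ we have $\langle Gf,\chi z\rangle=\langle f,z\rangle$ and $\langle\cH g,\chi z\rangle=0$. This gives the solvability statements. The symmetry of $\cR$ and of $K$ follows from that of $G$. For $E=\cR f$, we have
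\[
\langle\chi E_g,E\rangle=\langle G\chi E_g,\chi E+f\rangle=\langle E_g-\cH g,\chi E+f\rangle,
\]
which is \eqref{recip}. Since $E_g$ depends boundedly on $\cH g$, the operator $K$ has the form $\cH^*T\cH$ with $T$ bounded, so it is of trace class.

If $\cN=\{0\}$, then \eqref{LS} is equivalent to $E=E_{g+ia}$ with $a=K(g+ia)$. Thus $a=(I-iK)^{-1}Kg$, and iii) follows. The last estimate is the resolvent identity for $\kappa(K)=2(I-iK)^{-1}-I$.
\end{proof}

We next recall some results on H-convergence; see \cite[Chapters 1 and 2]{Allaire} and \cite[Chapters 6 and 10]{Tartar}. For uniformly elliptic and bounded sequences, H-convergence is local and metrizable, and it is implied by convergence almost everywhere. It has the following property. Suppose that $\eps_k$ H-converges to $\eps$, that $E_k\rightharpoonup E$ in $L^2$, and that $\curl E_k$ and $\dive(\eps_kE_k)$ are precompact in $H^{-1}_{\loc}$. Then $\eps_kE_k\rightharpoonup\eps E$.

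Let $\alpha<\beta$ be the numbers $1$ and $\eps_*$, and let $\lambda_-$ and $\lambda_+$ be their harmonic and arithmetic means. Let $\mathcal G$ be the set of symmetric matrices whose eigenvalues $\lambda_i$ lie in $[\lambda_-,\lambda_+]$ and satisfy
\begin{equation}\label{HS}
\sum_{i=1}^3\frac1{\lambda_i-\alpha}\le\frac1{\lambda_--\alpha}+\frac2{\lambda_+-\alpha},\qquad
\sum_{i=1}^3\frac1{\beta-\lambda_i}\le\frac1{\beta-\lambda_-}+\frac2{\beta-\lambda_+}.
\end{equation}
By the theorem of Murat--Tartar and Lurie--Cherkaev, every measurable field with values in $\mathcal G$ is an H-limit of scalar fields with values in $\{\alpha,\beta\}$ \cite[Theorems 2.1.2 and 2.2.13]{Allaire}.

Put $p=\alpha/(\alpha+\beta)<1/2$ and $c=\alpha+x(\beta-\alpha)$. For the matrix $cI$, all the inequalities defining $\mathcal G$ are strict when
\[
\frac{3p}{1+4p}<x<\frac{2-p}{5-4p}.
\]
This interval is nonempty because $(1-2p)^2>0$. We fix such a $c$, and $\delta>0$ such that $\mathcal G$ contains every symmetric matrix within distance $2\delta$ of $cI$.

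\begin{lemma}\label{lem-hom}
Let $\Omega$ be a design region. Let $\eps$ be equal to $\eps_\cO$ outside $\Omega$, with $|\eps-cI|\le2\delta$ in $\Omega$. Assume that $\cN=\{0\}$ at each $\omega_j$. Then there are bodies $A_k\subset\Omega$ such that, at each $\omega_j$, the medium $\eps_{A_k,\cO}$ has $\cN=\{0\}$ and its reactance converges to that of $\eps$ in trace norm.
\end{lemma}

\begin{proof}
By the results above, and by approximating measurable sets with finite unions of cubes, we find bodies $A_k\subset\Omega$ such that $\eps_k=\eps_{A_k,\cO}$ H-converges to $\eps$ in $B$. Write $\chi_k=\eps_k-I$.

Suppose that $E_k\rightharpoonup E$ and that $f_k=(I-G\chi_k)E_k$ converges strongly to $f$. We have
\[
\curl E_k=\curl f_k+\omega^2\curl\Phi_\omega*(\chi_kE_k),\qquad \dive(\eps_kE_k)=\dive f_k .
\]
Both are precompact in $H^{-1}_{\loc}$. Hence $\chi_kE_k\rightharpoonup\chi E$ and $(I-G\chi)E=f$. If $f=0$, then $E=0$, and
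\[
(I+P\chi_k)E_k=f_k+(G+P)\chi_kE_k\to0
\]
strongly, so that $E_k\to0$ strongly.

A contradiction argument now shows that $I-G\chi_k$ is invertible for large $k$, with a uniform bound. Taking $f_k=f$, we see that $\chi_k(I-G\chi_k)^{-1}$ converges to $\chi(I-G\chi)^{-1}$ in the weak operator topology. The conclusion follows since $\cH$ is Hilbert--Schmidt.
\end{proof}

\section{Proofs of the main results}\label{sec-main}

We construct the resonator in the first subsection. The second contains the two lemmas which describe its use, and the theorems are proved in the third.

\subsection{A perfectly hidden resonator}

The known compactly supported solutions do not directly give what we need, namely permeability $1$, a permittivity close to $I$, and a simple mode. We therefore give a complete construction.

\begin{lemma}\label{lem-res}
Let $\delta_0\in(0,1)$ and let $\Lambda\subset(0,\infty)\setminus\{1\}$ be finite. There exist a closed solid torus of revolution $\cT$, a ball $\cB\subset\cT$, and a permittivity $\eps^0$ with $|\eps^0-I|\le\delta_0$, such that the following hold.
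\begin{enumerate}
\item[i)] For $\omega=1$, the solutions of \eqref{maxwell} supported in $\cT$ are the multiples of one real field $\bE$, and $|\bE|=1$ in $\cB$. For $\omega\in\Lambda$, there is no nonzero solution supported in $\cT$.
\item[ii)] A solution of \eqref{maxwell} in the interior of $\cT$ which vanishes in $\cB$ vanishes almost everywhere in an inner collar of $\partial\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cL E=\curl\curl E-E$, and let $\gamma\in(0,1/10)$ be small. The main task is to find a compactly supported field with $|\cL\bE|\le C\gamma|\bE|$ everywhere. In this proof, $C$ denotes absolute constants. The constants $c',C'>0$ may depend on $\gamma$ and on the choices made in Step 1, but not on the index $n$ or on the parameter $L$ of Step 2.

Fix $\vartheta\in C^\infty(\R;[0,1])$ which vanishes near $(-\infty,0]$ and equals $1$ near $[1,\infty)$. Fix a smooth even function $\varrho$ with $\varrho(t)=|t|$ for $|t|\ge1$.

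\medskip
\noindent{\it Step 1: a periodic field supported in a slab.}
Choose integers $n_0$ and then $M$ so large that
\[
p_n=1+(n+n_0)^2/M,\qquad k_n=(p_n^2-1)^{1/2}\qquad(n\ge0)
\]
satisfy $k_0\le\gamma$ and $1\le r_n:=k_{n+1}/k_n\le1+\gamma$. Note that $\sum1/k_n<\infty$ and $1\le p_n/k_n\le p_0/k_0$.

Let $(y_n,f_n)=(x_2,e_2)$ for even $n$ and $(y_n,f_n)=(x_3,e_3)$ for odd $n$. For a function $a=a(x_1)$, set
\[
F_n[a]=-p_na'\cos(p_ny_n)\,e_1+k_n^2a\sin(p_ny_n)\,f_n .
\]
A computation gives
\begin{equation}\label{Fn}
\curl F_n[a]=-a'\sin(p_ny_n)\,e_1\times f_n,\qquad \cL F_n[a]=(a''-k_n^2a)\sin(p_ny_n)\,f_n .
\end{equation}
All the fields in this step are $2\pi M$-periodic in $x_2$ and $x_3$.

For $|x_1|\le d_0$, with $d_0$ large, define
\[
E=e^{-k_0\varrho(x_1)}\Big(\cos(p_0x_2)e_1+\frac{k_0}{p_0}\varrho'(x_1)\sin(p_0x_2)e_2\Big)
+\vartheta(d_0-|x_1|)e^{-2k_0\varrho(x_1)}\sin(p_0x_2)e_3 .
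\]
For $|x_1|\le1$, this field is within $C\gamma$ of $(\cos p_0x_2,0,\sin p_0x_2)$ in $C^2$. Hence $|E|\ge1/2$ and $|\cL E|\le C\gamma$ there.

For $x_1\ge1$, the first term is $F_0[e^{-k_0x_1}/(p_0k_0)]$. It is annihilated by $\cL$ and has length at least $k_0e^{-k_0x_1}/p_0$. The second term is orthogonal to it. For $1\le x_1\le d_0-1$, the operator $\cL$ multiplies the second term by $-3k_0^2$. For $d_0-1\le x_1\le d_0$, the image of the second term is bounded by $Ce^{-2k_0d_0}$. The case $x_1\le-1$ is symmetric. Thus, if $d_0$ is large, $E$ has no zero for $|x_1|\le d_0$, and
\begin{equation}\label{rel}
|\cL E|\le C\gamma|E| .
\end{equation}

We now transfer the field from the $n$-th mode to the next, for each $n$. Let $T>2$ be large, and set $d_{n+1}=d_n+2T/k_n$ and $d_\infty=\lim d_n<\infty$. In the $n$-th layer $d_n\le x_1\le d_{n+1}$, put $t=k_n(x_1-d_n)\in[0,2T]$ and
\[
E=F_n[a]+F_{n+1}[b],\qquad
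a=\alpha_n\vartheta(2T-t)\exp\Big(-t-2\gamma\int_0^t\vartheta\Big),\qquad b=\beta_n\vartheta(t)e^{-r_nt}.
\]
Here $\alpha_0=e^{-k_0d_0}/(p_0k_0)$, the number $\beta_n>0$ is determined by $p_na'=p_{n+1}b'$ at $t=T$, and $\alpha_{n+1}=\beta_ne^{-2r_nT}$. The pieces match smoothly.

For $1\le t\le2T-1$, the functions $M_1=-p_na'$ and $M_2=-p_{n+1}b'$ are positive, and
\begin{equation}\label{ratio}
M_2/M_1=e^{\lambda_n(t-T)},\qquad \lambda_n=1+2\gamma-r_n\in[\gamma,2\gamma].
\end{equation}
In this range $b''=k_{n+1}^2b$ and $a''=(1+2\gamma)^2k_n^2a$. By \eqref{Fn}, $\cL E$ is $4\gamma+4\gamma^2$ times the $f_n$-component of $E$, so \eqref{rel} holds.

For $0\le t\le1$, we have $|F_n[a]|\ge k_n^2a$ and $|\cL F_n[a]|\le C\gamma k_n^2a$. By \eqref{ratio},
\[
|F_{n+1}[b]|+|\cL F_{n+1}[b]|\le Cp_{n+1}k_{n+1}\beta_n\le Cp_nk_n\alpha_ne^{-\gamma T}.
\]
The right-hand side is at most $\gamma k_n^2a$ if $T$ is large, independently of $n$. For $2T-1\le t\le2T$ the roles are exchanged. There $\cL F_{n+1}[b]=0$ and $|F_{n+1}[b]|\ge k_{n+1}^2b$, while $|F_n[a]|+|\cL F_n[a]|\le\gamma k_{n+1}^2b$. Hence \eqref{rel} holds in the whole layer. We fix $T$.

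Set $w_n=p_nk_n\alpha_n$. Then $w_{n+1}\le(1+2\gamma)e^{-2T}w_n\le w_n/2$. In the $n$-th layer, for each fixed $j$,
\begin{equation}\label{upper}
|\nabla^jE|\le C'w_np_n^j,\qquad|\nabla^j\curl E|\le C'w_np_n^{j-1}.
\end{equation}
Since $p_n$ grows polynomially, $E$ extends smoothly by zero to $x_1\ge d_\infty$.

Let $\Xi_n$ be the set of points where $t=T$ and $\cos(p_ny_n)=-\cos(p_{n+1}y_{n+1})=\pm1$. We claim that, in the $n$-th layer,
\begin{equation}\label{lower}
|E|\ge c'w_n\min\{1,\,p_n\dist(x,\Xi_n)\}.
\end{equation}
For $t\le1$ and $t\ge2T-1$, this follows from the preceding bounds. In between, the last two components of $E$ control $w_n|\sin(p_ny_n)|$ and $w_n|\sin(p_{n+1}y_{n+1})|$. If both sines are small, the first component has modulus $|M_1\pm M_2|$, up to $C'w_n$ times their squares. The minus sign occurs when the cosines have opposite signs. Since $M_1+M_2\ge c'w_n$ and $|M_1-M_2|\ge c'w_n|t-T|$ by \eqref{ratio}, the claim follows.

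For $x_1\le-d_0$, we define $E$ by requiring that its first component be even in $x_1$ and the other two be odd. This matches the central part and preserves all the estimates.

\medskip
\noindent{\it Step 2: bending the slab.}
Let $L$ be a large multiple of $M$, and set
\[
\Psi(x)=\Big(r\cos\frac{x_3}{L^2},\ r\sin\frac{x_3}{L^2},\ (L+x_1)\sin\frac{x_2}{L}\Big),\qquad r=L^2+(L+x_1)\cos\frac{x_2}{L}.
\]
This map embeds $[-d_\infty,d_\infty]\times(\R/2\pi L\mathbb Z)\times(\R/2\pi L^2\mathbb Z)$ in $\R^3$ as a toroidal shell. Let $\cT$ be the solid torus bounded by its outer surface. The matrix $\nu=D\Psi^TD\Psi/|\det D\Psi|$ satisfies $\|\nu-I\|_{C^2}\le C'/L$. By the change of variables of transformation optics, the field $\bE=(D\Psi^{-T}\tilde E)\circ\Psi^{-1}$ associated with a periodic field $\tilde E$ satisfies
\begin{equation}\label{TO}
\curl\curl\bE=\frac{D\Psi\,\curl(\nu\curl\tilde E)}{|\det D\Psi|}\circ\Psi^{-1}.
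\end{equation}

The error $e=\curl((\nu-I)\curl E)$ is bounded by $C'|E|/L$ for $|x_1|\le d_0$. In the $n$-th layer, \eqref{upper} gives $|e|+|\nabla e|/p_n\le C'w_n/L$. We must correct this error at the zeros of $E$. For $\xi\in\Xi_n$, let
\[
P_\xi(x)=\psi(p_n(x-\xi))\,|x-\xi|^2\,v_\xi ,\qquad v_\xi\in\R^3 .
\]
Here $\psi$ is a fixed cutoff, equal to $1$ near the origin, whose support is so small that the $P_\xi$ have disjoint supports inside their layer. We have $\curl\curl(|x|^2v)=-4v$. Hence, for large $L$, there is a unique $v_\xi$ with $\curl(\nu\curl P_\xi)(\xi)=-e(\xi)$, and $|v_\xi|\le C'w_n/L$. We proceed in the same way for $x_1<0$, and set $\tilde E=E+\sum_\xi P_\xi$.

The field
\[
\tilde e=\curl(\nu\curl\tilde E)-\curl\curl E
\]
vanishes on $\Xi_n$ and obeys the same bounds as $e$. By \eqref{lower},
\[
|\tilde e|+|\tilde E-E|\le C'|E|/L
\]
everywhere. Now $D\Psi$ is within $C'/L$ of an orthogonal matrix. For large $L$, \eqref{rel} and \eqref{TO} thus give $|\cL\bE|\le C\gamma|\bE|$. Extended by zero, $\bE$ is smooth in $\R^3$. Its zeros in the open shell form a locally finite set. Let $U$ be the open shell with these points removed. It is connected.

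On the unit ball centered at $\Psi(0)$, and in suitable Cartesian coordinates, $\bE$ is within $C\gamma$ in $C^2$ of the field
\[
\mathbf b=(\cos x_2,0,\sin x_2),
\]
which satisfies $\cL\mathbf b=0$. Using a cutoff, we modify $\bE$ so that $\bE=\mathbf b$ in a ball $\cB\subset U$. The inequality $|\cL\bE|\le C\gamma|\bE|$ is preserved. With $\mathbf r=\cL\bE$, set
\[
\eps^1=I+\frac{\mathbf r\otimes\bE+\bE\otimes\mathbf r}{|\bE|^2}-\frac{(\mathbf r\cdot\bE)\,\bE\otimes\bE}{|\bE|^4}\ \text{ in }U,\qquad\eps^1=I\ \text{ elsewhere}.
\]
Then $\curl\curl\bE=\eps^1\bE$ in $\R^3$. The field $\eps^1$ is smooth in $U$ and equals $I$ in $\cB$. If $\gamma$ is small, $|\eps^1-I|\le C\gamma\le\delta_0/2$.

\medskip
\noindent{\it Step 3: removing the other modes.}
Let $\sigma=I-\bE\otimes\bE/|\bE|^2$ in $U$, $\sigma=I$ in $\cT\setminus U$, and $\sigma=0$ outside $\cT$. Then $\sigma\ge0$ and $\sigma\bE=0$. Hence $\bE$ is a solution for every $\eps^1+s\sigma$.

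Fix $\omega\in\Lambda\cup\{1\}$. If $E_s$ and $E_{s'}$ are solutions supported in $\cT$ for two different values $s$ and $s'$, an integration by parts gives $\int\sigma E_s\cdot E_{s'}=0$. Since $L^2$ is separable, for all but countably many $s$ every such solution satisfies $\sigma E_s=0$. Choose $s\in(0,\delta_0/2)$ with this property for all $\omega\in\Lambda\cup\{1\}$, and set $\eps^0=\eps^1+s\sigma$. As $\eps^0$ is smooth in $U$, assertion ii) follows from unique continuation.

Let $E$ be a solution supported in $\cT$ at one of these frequencies. Then $E=0$ in $\cT\setminus U$. In $\cB$ we have $E=f\mathbf b$ for a scalar function $f$, together with $\Delta E+\omega^2E=0$ and $\dive E=0$. These equations read
\[
\big(\Delta f+(\omega^2-1)f\big)\mathbf b+2\,\partial_2f\,\partial_2\mathbf b=0,\qquad\cos x_2\,\partial_1f+\sin x_2\,\partial_3f=0 .
\]
Since $\partial_2\mathbf b$ is a unit vector orthogonal to $\mathbf b$, the first gives $\partial_2f=0$. The second then shows that $f$ is a constant, and so $(\omega^2-1)f=0$. Thus $E-f\bE$ is a solution at frequency $\omega$ which vanishes in $\cB$, and hence in $U$. This proves i).
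\end{proof}

\subsection{Some useful lemmas}

We apply Lemma~\ref{lem-res} with $\delta_0=\delta/c$ and $\Lambda=\{\omega_k/\omega_j;\ k\ne j\}$. A {\it resonator of frequency $\omega_j$} is a translate of the medium $c\,\eps^0(\sqrt c\,\omega_jx)$, restricted to the correspondingly scaled torus. It supports exactly one mode at $\omega_j$, and none at the other frequencies. We fix $\ell\ge3$ so that each of these tori fits in a ball of radius $\ell-2$.

Let $\Omega\subset B_R$ be a design region with an object $\eps_\cO$, and take $B=B_R$. Given finitely many disjoint balls of radius $\ell$ in $\Omega$, we place one resonator in each of them, at distance at least $2$ from its boundary. We denote the tori, the small balls and the modes by $\cT_i$, $\cB_i$ and $\bE_i$. The sets
\[
\Omega_0=\Omega\setminus\bigcup_i\cT_i\qquad\text{and}\qquad V=\R^3\setminus\Big(\cO\cup\bigcup_i\cT_i\Big)
\]
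are open and connected. For $|s|<\delta$, let $\eps_s$ be equal to the permittivity of the resonator in each $\cT_i$, to $(c+s)I$ in $\Omega_0$, and to $\eps_\cO$ outside $\Omega$.

\begin{definition}
Let $\cI$ be a subset of the resonators. A permittivity $\eps$ is {\it $\cI$-admissible} if, for some $|s|<\delta$, it equals $\eps_s$ outside $\bigcup_{i\notin\cI}\cB_i$, and if for each $j$ the space $\cN$ at $\omega_j$ is spanned by the modes $\bE_i$, $i\in\cI$, of frequency $\omega_j$.
\end{definition}

An $\cI$-admissible permittivity is regular at each $\omega_j$. We denote its reactance at $\omega_j$ by $K_j(\eps)$. We shall use two observations on solutions $E$ of \eqref{maxwell} in $\R^3$.
\begin{enumerate}
\item[(a)] If $\eps=\eps_s$ in $V$ and $E=0$ in $\Omega_0$, then $E=0$ in $V$. Indeed, $E$ solves the vacuum equation in $V$ and is thus analytic there.
\item[(b)] If $\eps$ is $\cI$-admissible, $i\in\cI$, and $E=0$ in $\cB_i$, then $E=0$ in $V$. Indeed, $E$ vanishes in an inner collar of $\partial\cT_i$ by Lemma~\ref{lem-res}. In the connected open set formed by this collar, $\partial\cT_i$ and $\Omega_0$, it therefore solves the equation with the constant permittivity $c+s$. Hence $E=0$ in $\Omega_0$, and (a) applies.
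\end{enumerate}

The following lemma is the heart of the argument. It is where the mechanism of \cite{NT} is used.

\begin{lemma}\label{lem-act}
Let $\eps$ be $\cI$-admissible and let $i\in\cI$ have frequency $\omega_j$. Let $v\in X$ be real, $\lambda\in\R$, and $\eta>0$. There exists an $(\cI\setminus\{i\})$-admissible permittivity $\eps'$, equal to $\eps$ outside $\cB_i$, such that $|\eps'-\eps|\le\eta$ and
\[
\|K_j(\eps')-K_j(\eps)-\lambda\,v\otimes v\|_1\le\eta,\qquad\|K_k(\eps')-K_k(\eps)\|_1\le\eta\quad\text{for }k\ne j .
\]
\end{lemma}

\begin{proof}
We first work at the frequency $\omega_j$. Write $\cN=\R\bE_i\oplus\cN'$, where $\cN'$ is spanned by the other modes. These vanish in $\cT_i$. Let $\mathcal W$ be the space of real $w\in[C_c^\infty(\cB_i)]^3$ with $\langle w,\bE_i\rangle=0$. Then $\mathcal W\perp\cN$. Set
\[
v_w=\cH^*(\chi\cR w+w)\quad\text{for }w\in\mathcal W .
\]

We claim that the $v_w$ are dense among the real elements of $X$. Let $g$ be real and orthogonal to all of them. By \eqref{recip}, $E_g\perp\mathcal W$. Hence $E_g=a\bE_i$ in $\cB_i$ for some $a\in\R$. By (b), the solution $E_g-a\bE_i$ has compact support, so it belongs to $\cN$. Therefore
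\[
\cH g=(I-G\chi)(E_g-a\bE_i)=0\quad\text{in }B,
\]
and $g=0$. This proves the claim. We may thus assume that $v=v_w$ for some $w\in\mathcal W$, and also that $\lambda\neq0$.

Since $|\bE_i|=1$ in $\cB_i$, the symmetric matrix field
\[
\sigma=w\otimes\bE_i+\bE_i\otimes w-(w\cdot\bE_i)\,\bE_i\otimes\bE_i
\]
is bounded, is supported in $\cB_i$, and satisfies $\sigma\bE_i=w$. Define $d\in\R$ and $\tau$ by
\[
d+\langle w,\cR w\rangle=-1/\lambda,\qquad\tau=d\,|\cB_i|^{-1}\mathbf 1_{\cB_i}I .
\]
Then $\langle\tau\bE_i,\bE_i\rangle=d$. For small $t>0$, set $\eps'=\eps+\pi_t$ with $\pi_t=t\sigma+t^2\tau$.

Consider the equation
\begin{equation}\label{pert}
E=\cH g+G(\chi E+\pi_tE).
\end{equation}
We decompose the unknown, rescaling its resonant part:
\[
E=y+\frac{a}{t}\,\bE_i+z,\qquad y\perp\cN,\quad a\in\R,\quad z\in\cN' .
\]
Then
\[
\pi_tE=aw+t(\sigma y+a\tau\bE_i)+t^2\tau y .
\]
By Lemma~\ref{lem-K}, equation \eqref{pert} holds if and only if $y=E_g+\cR\pi_tE$ and $\langle\pi_tE,\bE_i\rangle=0$. Since $\langle w,\bE_i\rangle=0$, the second condition can be divided by $t$. We obtain the equivalent system
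\begin{equation}\label{system}
\begin{cases}
y=E_g+a\cR w+t\,\cR(\sigma y+a\tau\bE_i+t\tau y),\\[4pt]
\langle w,y\rangle+da+t\langle\tau y,\bE_i\rangle=0 .
\end{cases}
\end{equation}
For $t=0$, the linear operator acting on $(y,a)$ in \eqref{system} is invertible, because $d+\langle w,\cR w\rangle\ne0$. By \eqref{recip}, the solution is then
\[
a=\lambda\langle w,E_g\rangle=\lambda\langle v,g\rangle,\qquad y=E_g+a\cR w .
\]
For small $t$ the operator remains invertible, and its inverse changes by $O(t)$ in norm. Taking $g=0$, we find that the space $\cN$ for $\eps'$ is $\cN'$. Since $\cH^*\chi\cN=\{0\}$, we also have
\[
K_j(\eps')g=\cH^*(\chi y+\pi_tE)=K_j(\eps)g+\lambda\langle v,g\rangle v+\cH^*T_t\cH g,
\]
where $T_t$ is an operator of norm $O(t)$. The last term is $O(t)$ in trace norm.

At a frequency $\omega_k\ne\omega_j$, all the elements of $\cN$ vanish in $\cB_i$. Equation \eqref{pert} reduces to $E=y+z$ with $z\in\cN$ and $y=E_g+\cR\pi_ty$. For small $t$, the space $\cN$ is therefore unchanged, and the reactance changes by $O(t)$ in trace norm. It remains to choose $t$ small.
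\end{proof}

The reactance of $\eps_s$ could be large in harmonics of very high degree, because of accidental resonances. The next lemma shows that this can be avoided, uniformly in the geometry and in the object.

\begin{lemma}\label{lem-avg}
Let $\cI$ be the set of all the resonators. For all but countably many $s\in(-\delta,\delta)$, the medium $\eps_s$ is $\cI$-admissible. Moreover, there exists $C_1$, depending only on $\eps_*,\omega_1,\dots,\omega_m$, such that for every $n\ge C_1R$ one of these values of $s$ satisfies
\begin{equation}\label{tail}
\|K_j(\eps_s)-\Pi_nK_j(\eps_s)\Pi_n\|_1\le e^{-n}/4\quad\text{for }1\le j\le m .
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $\eps_*$ and on the frequencies. Note that $R\ge\ell\ge3$. Fix $\omega=\omega_j$, write $\chi_s=\eps_s-I$, and let $P_0$ be the multiplication by $\mathbf 1_{\Omega_0}$.

If $E=G\chi_sE$ and $E'=G\chi_{s'}E'$, the symmetry of $G$ gives $(s-s')\langle P_0E,E'\rangle=0$. Hence, for all but countably many $s$, every element of $\cN$ vanishes in $\Omega_0$. By (a), it is then a sum of solutions supported in $\cO$ and in the tori $\cT_i$. The first assertion follows from Definition~\ref{def-design} and Lemma~\ref{lem-res}. From now on, we only consider these values of $s$. The space $\cN$ does not depend on $s$, and we write $\cR_s$ for the operator of Lemma~\ref{lem-K}.

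\medskip
\noindent{\it Step 1: a fractional moment bound.}
Fix one admissible value $s_0$, and let $Y=P_0\cR_{s_0}P_0$. This is a bounded self-adjoint operator on $[L^2(\Omega_0)]^3$. For $f$ in this space, $E=\cR_sf$ satisfies $E=\cR_{s_0}f'$ with $f'=f+(s-s_0)P_0E$. Hence $(I-(s-s_0)Y)f'=f$. The self-adjoint operator $I-(s-s_0)Y$ is thus surjective, and so invertible, and
\[
P_0\cR_sP_0=Y\big(I-(s-s_0)Y\big)^{-1}.
\]
By the spectral theorem,
\[
\langle\cR_sf,f\rangle=\int_\R\frac{d\mu(x)}{x-s}
\]
for a positive measure $\mu$ of mass at most $\|f\|^2$. The weak type $(1,1)$ inequality for the Hilbert transform of a measure \cite{Loomis} states that the set of $s$ where this integral exceeds $\Gamma$ in modulus has measure at most $C\|f\|^2/\Gamma$. Integrating in $\Gamma$ and polarizing, we obtain
\begin{equation}\label{fm}
\int_{-\delta}^{\delta}|\langle\cR_sf,\tilde f\rangle|^{1/2}\,ds\le C\|f\|^{1/2}\|\tilde f\|^{1/2}\quad\text{for }f,\tilde f\in[L^2(\Omega_0)]^3 .
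\end{equation}

\medskip
\noindent{\it Step 2: replacing incident waves by sources in $\Omega_0$.}
Let $\phi\in C_c^\infty(D)$ be equal to $1$ at the points at distance at least $1$ from $\R^3\setminus D$, with $\|\phi\|_{C^2}\le C$. In particular, $\phi=1$ near $\cO$ and near the tori. For real $g$, set $u=\cH g$ and
\[
q=\omega^{-2}(\curl\curl-\omega^2)(\phi u),\qquad f=q+\chi_s(1-\phi)u .
\]
Both fields vanish outside $\Omega_0$. Moreover, $f=f^0+sf^1$, where $f^0$ and $f^1$ do not depend on $s$ and have $L^2$ norms at most $C\|u\|_{H^1(B)}$.

By \eqref{nonrad}, the field $E=E_g-(1-\phi)u$ satisfies
\[
E=G(\chi_sE_g+q)=G(\chi_sE+f).
\]
Hence $E-\cR_sf\in\cN$. Let $\tilde u$ and $\tilde f$ be associated in the same way with a second real element $\tilde g$. Using $\cH^*q=0$ and \eqref{recip}, we get
\[
\langle K_j(\eps_s)g,\tilde g\rangle=\langle\chi_sE+f,\tilde u\rangle=\langle E_{\tilde g},f\rangle=\langle\cR_s\tilde f,f\rangle+\langle(1-\phi)\tilde u,f\rangle .
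\]
It follows from \eqref{fm} that
\begin{equation}\label{fmK}
\int_{-\delta}^\delta|\langle K_j(\eps_s)g,\tilde g\rangle|^{1/2}\,ds\le C\|\cH g\|_{H^1(B)}^{1/2}\|\cH\tilde g\|_{H^1(B)}^{1/2}.
\end{equation}

\medskip
\noindent{\it Step 3: summation.}
Let $(g_a)$ be an orthonormal basis of $X$ made of real vector spherical harmonics, and set $h_a=\|\cH g_a\|_{H^1(B)}$. We always have $h_a\le CR^{3/2}$. If $g_a$ has degree $k\ge3$, the components of $g_a$ and of $\theta\otimes g_a$ are orthogonal to the polynomials of degree at most $k-3$. Taylor's formula for the exponential gives
\[
h_a\le CR^{3/2}\frac{(\omega R)^{k-2}}{(k-2)!}.
\]
This is at most $e^{-8k}$ if $k\ge C_1R$ and $C_1$ is large. For $n\ge C_1R$, we deduce that
\[
\sum_ah_a^{1/2}\le Cn^3,\qquad\sum_{\deg g_a>n}h_a^{1/2}\le Ce^{-3n}.
\]
We sum \eqref{fmK} over $j$ and over the pairs $(g_a,g_b)$ in which at least one degree exceeds $n$. For some admissible $s$, we obtain
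\[
\sum_j\sum_{(a,b)}|\langle K_j(\eps_s)g_a,g_b\rangle|^{1/2}\le Cn^3e^{-3n}.
\]
The trace norm of a matrix is at most the sum of the moduli of its entries. The left-hand side of \eqref{tail} is therefore at most $Cn^6e^{-6n}$. The conclusion follows after increasing $C_1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm1}, \ref{thm2}, and \ref{thm3}}

Every $S\in\cS$ can be written as $e^{i\Theta}$ with $\Theta$ real, symmetric and of trace class. Indeed, reciprocity implies that the eigenspaces of $S$ are invariant under $\cC$, and we take the arguments of the eigenvalues in $(-\pi,\pi]$.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm2}.}
By perturbing $\Theta$ so that $-1$ is not an eigenvalue, we find real symmetric operators $K_j^\sharp=\Pi_nK_j^\sharp\Pi_n$ with
\[
\|\kappa(K_j^\sharp)-S_j\|_1\le e^{-n}/4 .
\]
Place $N_n$ resonators of each frequency in $\Omega$, and choose $s$ by Lemma~\ref{lem-avg}. Diagonalizing in $X_n$, we write
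\[
K_j^\sharp-\Pi_nK_j(\eps_s)\Pi_n=\sum_{a=1}^{N_n}\lambda_{j,a}\,v_{j,a}\otimes v_{j,a}
\]
with $\lambda_{j,a}\in\R$ and real $v_{j,a}$.

We apply Lemma~\ref{lem-act} successively to the $mN_n$ resonators, one for each pair $(j,a)$, with a sufficiently small $\eta$. This yields a permittivity $\eps$ with $|\eps-cI|\le2\delta$ in $\Omega$ and $\cN=\{0\}$ at each frequency. By \eqref{tail}, it can be chosen so that
\[
\|K_j(\eps)-K_j^\sharp\|_1<\tfrac38e^{-n}\quad\text{for }1\le j\le m .
\]
By Lemma~\ref{lem-hom}, the same strict inequalities hold for $\eps_{A,\cO}$, with a suitable body $A\subset\Omega$. Lemma~\ref{lem-K} now gives unique solvability and \eqref{thm2-est}. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thm1}.}
Write $S_j=e^{i\Theta_j}$. The operators $e^{i\Pi_n\Theta_j\Pi_n}\in\cS_n$ converge to $S_j$ in trace norm. The ball $B_{n/C_1}$ contains a number of disjoint balls of radius $\ell$ which grows like $n^3$, whereas $mN_n=O(n^2)$. It suffices to apply Theorem~\ref{thm2} to this ball, with $\cO=\emptyset$ and $n$ large. \qed

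\medskip
\noindent{\bf Proof of Corollary~\ref{cor1}.}
Both regions lie in $B_{2W}$. If $W\ge h\ge4\ell$, each contains at least $c_0W^2h/\ell^3$ disjoint balls of radius $\ell$, where $c_0>0$ is an absolute constant. On the other hand, $mN_n\le CW^2$ with $C$ independent of $W$ and $h$. Theorem~\ref{thm2} applies as soon as $h\ge C\ell^3/c_0$. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thm3}.}
Place a single resonator of frequency $\omega_1$ in $\Omega=B_\ell$. Fix an admissible $s$, and let $K=K_1(\eps_s)$. Choose real unit vectors $g_k\in X$ supported in two antipodal caps whose radius tends to zero. Then $\|g_k\|_{L^1}\to0$ and $g_k\rightharpoonup0$, so that $Kg_k\to0$.

By Lemmas~\ref{lem-act} and \ref{lem-hom}, there are bodies $A_k\subset B_\ell$ whose reactances $K^{(k)}$ satisfy $\|K^{(k)}-K-g_k\otimes g_k\|_1\to0$. Hence $K^{(k)}g_k-g_k\to0$. Since $(1+i)/(1-i)=i$, it follows that
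\[
\|(S(\omega_1,\eps_{A_k})-I)g_k\|\to\sqrt2 .
\]
By the definition of the far field operator, the left-hand side is at most
\[
\frac{\omega_1}{2\pi}\,\Sigma(A_k)^{1/2}\|g_k\|_{L^1}.
\]
Therefore $\Sigma(A_k)\to+\infty$. \qed

\section{Optimality of the volume}\label{sect-opt}

In Theorem~\ref{thm2}, a volume of order $N_n$ is used to control $N_n$ channels. We show here that this cannot be improved by more than a logarithmic factor. We fix one frequency $\omega$ and take $\cO=\emptyset$.

\begin{proposition}\label{prop-opt}
Let $R\ge2$ and let $A\subset B_R$ be a body. The number of eigenvalues of $S(\omega,\eps_A)$ with negative real part, counted with multiplicity, is at most $C|A|\log R$, where $C$ depends only on $\omega$ and $\eps_*$.
\end{proposition}

\begin{proof}
We regard $G$ and $P$ as operators on complex fields in $[L^2(A)]^3$, and $\cH$ as an operator into this space. Put $\zeta=1/(\eps_*-1)$. By \eqref{LS}, the field $p=\chi E$ depends linearly on $g$, and
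\begin{equation}\label{LSp}
(\zeta-G-i\cH\cH^*)p=\cH g,\qquad Sg-g=2i\cH^*p .
\end{equation}
Either $\zeta>0$ or $\zeta<-1$. Since $0\le P\le I$, there is $c_1>0$, depending only on $\eps_*$, such that $|\langle(\zeta+P)p,p\rangle|\ge4c_1\|p\|^2$.

The Fourier transform gives
\[
G+P=\mathrm{p.v.}\int_0^\infty\frac{\omega^2}{r^2-\omega^2}\,J_r\,dr,
\]
where $J_r\ge0$ has the kernel
\[
(2\pi)^{-3}r^2\int_{\bS^2}e^{ir(x-y)\cdot\theta}(I-\theta\otimes\theta)\,d\theta .
\]
In particular, $\|J_r\|_1=Cr^2|A|$. We split the integral into three parts.
\begin{enumerate}
\item[i)] The part $r>r_0$ has norm at most $\omega^2/(r_0^2-\omega^2)$. This is at most $c_1$ for a suitable constant $r_0>2\omega$.
\item[ii)] For $\eta<\omega/2$, the part $|r-\omega|<\eta$ has a kernel bounded by $C\eta R$, since the $r$-derivative of the kernel of $J_r$ is bounded by $CR$ there. Its norm is at most $C\eta R^4$. This is at most $c_1$ if $\eta$ is a small multiple of $R^{-4}$.
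\item[iii)] The remaining part has trace norm at most $C|A|\log R$. Its norm is thus at most $c_1$ on a subspace of codimension at most $C|A|\log R$.
\end{enumerate}
We also have $\|\cH\cH^*\|_1=C|A|$. Hence there is a subspace $Z$, of codimension at most $C|A|\log R$, such that
\[
|\langle(\zeta-G)p,p\rangle|\ge c_1\|p\|^2\quad\text{and}\quad\|\cH^*p\|^2\le\tfrac12c_1\|p\|^2\qquad\text{for }p\in Z .
\]

Suppose that the number of eigenvalues in question exceeds the codimension of $Z$. Then there is a unit vector $g$, in the span of the corresponding eigenvectors, for which $p\in Z$. We have $\|Sg-g\|\ge\sqrt2$. On the other hand, pairing \eqref{LSp} with $p$ and taking real parts, we get $c_1\|p\|^2\le\|\cH^*p\|$. Hence $\|\cH^*p\|^2\le\frac12\|\cH^*p\|$, and $\|Sg-g\|\le1$. This is a contradiction.
\end{proof}

Now take the target $I-2\Pi_n\in\cS_n$, with $n\ge C_1R$. If a body $A\subset B_R$ satisfies \eqref{thm2-est} for this target, the real part of its scattering matrix is negative definite on $X_n$. By Proposition~\ref{prop-opt},
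\[
|A|\ge\frac{N_n}{C\log R}\ge\frac{N_n}{C\log N_n}.
\]
We do not know whether the logarithm can be removed.

\end{document}
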